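# Finite-time collapse in dissipative kinetic equations: inelastic hard spheres, myxobacteria and the local Vicsek model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the spatially inhomogeneous Boltzmann equation for inelastic hard spheres in $\mathbb R^3$ breaks down in finite time from Gaussian data, for every restitution coefficient $0<e<1$. Any rotation-invariant weak solution that reaches an explicit time has unbounded density and infinitely many collisions. We also prove finite-time blow-up of the density for the Kanzler–Schmeiser myxobacteria equation with Maxwellian kernel and for the local Vicsek–Fokker–Planck equation. For these two models, whatever the angular diffusion and the total mass, the blow-up data are dense in the positive cone of $L^p$ for $1\le p<2$.

## 1. Introduction and results

### 1.1 Previous work

Kanzler and Schmeiser [1] added angular diffusion to the myxobacteria model of [2]. They proved global existence for data $H^2$-close to the uniform state when the diffusion is large compared with the mass. As they point out, the lack of an entropy estimate obstructs a large-data theory for dissipative Boltzmann equations in general.

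The basic equation of this kind is the inelastic Boltzmann equation of granular gases (see the surveys [3, 4]). Global solutions are known in the spatially homogeneous case [5], in one dimension [6], near vacuum [7], and for weakly inhomogeneous data with a thermal bath [8]. For the local Vicsek equation, Bouin and Frouvelle [9] proved global existence near subcritical uniform states, and noted that other solutions could explode in finite time.

Singularities are known for inelastic particle systems [10], for granular hydrodynamics [11, 12], and for monokinetic solutions of a local alignment equation [13]. For a one-dimensional Vlasov-type granular model, Carrillo, Shu, Wang and Xu [14] constructed blow-up solutions of infinite mass, and gave numerical and heuristic evidence for finite mass. Recent blow-up results for elastic collisions [15, 16] concern very hard potentials.

To my knowledge, it was open whether smooth finite-mass solutions can break down for inelastic hard spheres, for the equation of [1], or for the equation of [9]. We show that they can.

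### 1.2 Inelastic hard spheres

Let $0\le e<1$ and $\mu\ge0$, and consider
$$\partial_tf+v\cdot\nabla_xf=Q_e(f)+\mu\Delta_vf,\qquad x,v\in\mathbb R^3. \tag{1}$$
With $u=v-v_*$ and $n\in S^2$, the post-collisional velocities are
$$v'=v-\tfrac{1+e}2(u\cdot n)n,\qquad v_*'=v_*+\tfrac{1+e}2(u\cdot n)n,$$
and
$$\langle Q_e(f),\Phi\rangle=\frac12\iiint|u\cdot n|\,(\Phi'+\Phi_*'-\Phi-\Phi_*)\,ff_*\,dn\,dv\,dv_* .$$
Set
$$\rho=\int f\,dv,\quad j=\int vf\,dv,\quad D=\iint|v-v_*|^3ff_*\,dv\,dv_*,\quad \kappa=\frac\pi4(1-e^2).$$
For a datum $f_0\ge0$ with $(1+|x|+|v|^2)f_0\in L^1$, put
$$M=\iint f_0,\quad E_0=\iint|v|^2f_0,\quad R_0=\iint|x|f_0,\quad P_0=-\iint \frac{x\cdot v}{|x|}f_0 .$$

A *weak solution* on $[0,T]$ is a function $f\ge0$ with $\sup_t\|f(t)\|_{L^1}<\infty$ such that, for all $t\le T$ and $\Phi\in C_c^\infty(\mathbb R^6)$,
$$\iint|v|^2f(t)+\kappa\int_0^t\!\!\int D\le E_0+6\mu Mt, \tag{2}$$
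$$\iint\Phi\,(f(t)-f_0)=\int_0^t\!\!\iint(v\cdot\nabla_x\Phi+\mu\Delta_v\Phi)f+\int_0^t\!\!\int\langle Q_e(f),\Phi\rangle . \tag{3}$$
Rapidly decaying classical solutions satisfy (2) with equality.

We say that $f$ has *radial flux* if $j(t,x)$ is parallel to $x$ almost everywhere. This holds if $f$ is rotation invariant, meaning $f(t,Ox,Ov)=f(t,x,v)$ for all $O\in SO(3)$. We write $B_r=\{|x|\le r\}$.

**Theorem 1.** *There are absolute constants $C_0,c_0>0$ with the following property. Let $W=(E_0+6\mu MT)/\kappa$, and suppose that*
$$\gamma:=P_0-\frac{R_0}T-C_0W^{3/4}T^{1/2}>0. \tag{4}$$
*Let $f$ be a weak solution of (1) on $[0,T]$ with radial flux.*

*(a) The density concentrates at the origin:*
$$\liminf_{\delta\to0}\ \frac1\delta\int_0^T\!\!\int_{B_\delta}\rho\,dx\,dt\ \ge\ c_0\frac{\gamma^3}{W^2}.$$
*In particular, $\rho\notin L^1(0,T;L^{3/2}(B_1))$.*

*(b) If $\mu=0$, the number of collisions near the origin is infinite: for every $\eta>0$,*
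$$\int_0^T\!\!\int_{B_\eta}\iint|v-v_*|ff_*\,dv\,dv_*\,dx\,dt=\infty .$$

Take $f_0=\lambda g$ with $P_0(g)>0$, and fix $T>R_0(g)/P_0(g)$. Then $P_0-R_0/T$ is a positive multiple of $\lambda$, while the last term in (4) is $O(\lambda^{3/4})$. So (4) holds for every profile with net inward momentum once $\lambda$ is large.

**Corollary 2.** *Let $\mu=0$ and $0<e<1$. Let $g\ge0$ be continuous, rotation invariant and bounded by a Gaussian in $(x,v)$, with $P_0(g)>0$. The datum $\lambda g$ generates a unique maximal mild solution that is bounded by a Gaussian on compact time intervals. Its lifespan satisfies*
$$\limsup_{\lambda\to\infty}T^*(\lambda)\le R_0(g)/P_0(g).$$
*For $g=\exp(-|x|^2-|x+v|^2)$, we have $T^*\le2$ whenever $\lambda\ge C(1-e^2)^{-3}$, with $C$ absolute.*

For this last $g$, the local Maxwellian $\lambda g(x-tv,v)$ is a global solution of the elastic equation for every $\lambda$. The breakdown is therefore caused by inelasticity.

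### 1.3 Myxobacteria and Vicsek particles

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $\omega(\varphi)=(\cos\varphi,\sin\varphi)$, and consider
$$\partial_tf+\omega(\varphi)\cdot\nabla_xf=\mu\partial_\varphi^2f+Q(f),\qquad x\in\mathbb T^2,\ \varphi\in\mathbb T. \tag{5}$$
Here $\rho=\int f\,d\varphi$, and $Q$ is one of
$$Q_M(f)=2\int_{-\pi/4}^{\pi/4}f(\varphi+a)f(\varphi-a)\,da+f(\varphi+\pi)\int_{-\pi/2}^{\pi/2}f(\varphi+a)\,da-\rho f,$$
$$Q_V(f)=-\partial_\varphi\Big(f\int\sin(\varphi_*-\varphi)f(\varphi_*)\,d\varphi_*\Big).$$
The operator $Q_M$ is the alignment and reversal operator of [1] with the Maxwellian kernel $b\equiv1$. The operator $Q_V$ gives the planar equation of [9], up to normalization.

**Theorem 3.** *Let $Q=Q_M$ and $\mu\ge0$, or $Q=Q_V$ and $\mu>0$. Let $1\le p<2$ and $\varepsilon>0$, and let $\bar f\in L^p(\mathbb T^2\times\mathbb T)$ be nonnegative and nonzero. There is a smooth, strictly positive $f_0$ with the same mass as $\bar f$ and $\|f_0-\bar f\|_{L^p}<\varepsilon$, whose solution has lifespan $T^*<\varepsilon$ and satisfies*
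$$\int_0^{T^*}\|\rho(t)\|_{L^\infty}\,dt=\infty .$$

Thus the smallness assumption in the global existence theorem of [1] cannot be removed, however large the ratio of diffusion to mass. Nor can it be weakened to smallness in $L^p$ with $p<2$.

**Scope.** Theorem 1 does not describe the first singularity, and does not assert that a weak continuation exists or that a Dirac mass forms. Stability under non-radial perturbations is not addressed. Theorem 3 does not cover the other kernel of [1], $b=|\sin(\varphi-\varphi_*)|$.

**Method.** In both theorems, dissipation bounds the pressure, which is then too weak to stop a dense converging flow. The first proof uses the Morawetz multiplier [17] and a moment lemma of Lions–Perthame type [18]. The second uses interaction functionals of Bony type [19].

## 2. Proof of Theorem 1

In this section $C$ denotes absolute constants. Fix $\chi\in C_c^\infty(\mathbb R^3;[0,1])$, equal to $1$ on $B_1$ and supported in $B_2$. Define
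$$N_k(\delta)=\frac1\delta\int_0^T\!\!\int_{B_\delta}\int|v|^kf\,dv\,dx\,dt .$$
Since $\kappa<1$, inequality (2) gives
$$\sup_t\iint|v|^2f\le W,\qquad\int_0^T\!\!\int D\le W,\qquad \mu MT\le W. \tag{6}$$

### Step 1. The virial identity

Expand $\Phi'+\Phi'_*-\Phi-\Phi_*$ about $(v+v_*)/2$. The constant and linear terms cancel, and all four velocities lie within $|u|/2$ of that point. Hence
$$|\langle Q_e(f),\Phi\rangle|\le C\|\nabla_v^2\Phi\|_\infty D. \tag{7}$$

Cut off with $\chi(x/R)$ and use dominated convergence. This extends (3) to smooth $\Phi$ that are compactly supported in $v$ and have $\Phi,\nabla_x\Phi,\nabla_v^2\Phi$ bounded.

Let $a(x)\ge0$ be smooth, with bounded first and second derivatives. Apply (3) to $\chi(v/R)\,v\cdot\nabla a$ and, if $a$ is bounded, to $\chi(v/R)\,a$. Their $v$-Hessians are $O(1/R)$, so the collision and diffusion terms vanish as $R\to\infty$. Therefore mass is conserved and, in time-integrated form,
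$$\frac d{dt}\int a\rho=\iint v\cdot\nabla a\,f,\qquad \frac d{dt}\iint v\cdot\nabla a\,f=\iint\nabla^2a(v,v)f .$$
The first identity extends to unbounded $a$ by approximating with $R\tanh(a/R)$. Combining the two,
$$\int a\rho(T)=\iint af_0+T\iint v\cdot\nabla a\,f_0+\int_0^T(T-t)\iint\nabla^2a(v,v)f . \tag{8}$$

### Step 2. A local third moment

We claim that
$$N_3(r)\le CW\qquad\text{for all }r>0. \tag{9}$$
Let $b(x)=(r^2+|x|^2)^{1/2}$. Then $b$ is convex, $|\nabla b|\le1$, and $\nabla^2b\ge(3r)^{-1}\mathrm{Id}$ on $B_r$. For $0<\epsilon\le1\le R$, take
$$\Phi=\chi(v/R)\,(\epsilon^2+|v|^2)^{1/2}\,v\cdot\nabla b(x).$$
This function satisfies
$$|\Phi|\le\epsilon^2+|v|^2,\qquad |\nabla_v^2\Phi|\le C,\qquad v\cdot\nabla_x\Phi\ge\frac{|v|^3}{3r}\,\chi(v/R)\,\mathbf 1_{B_r}(x).$$
By (3), (6) and (7),
$$\int_0^T\!\!\iint v\cdot\nabla_x\Phi\,f\le CW+2\epsilon^2M.$$
Letting $\epsilon\to0$ and $R\to\infty$ proves (9).

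### Step 3. Dissipation bounds the centrifugal force

Let $v_\perp$ be the component of $v$ orthogonal to $x$, and set
$$p=\int|v_\perp|^2f\,dv,\qquad q=\int|v_\perp|^3f\,dv.$$
The key estimate is
$$\int_0^T\!\!\int\frac{p}{|x|}\,dx\,dt\le C_0W^{3/4}T^{1/2}. \tag{10}$$

Since the flux is radial, $|v-j/\rho|\ge|v_\perp|$ wherever $\rho>0$. Jensen's inequality in $v_*$ gives
$$D\ge\rho\int|v-j/\rho|^3f\,dv\ge\rho q .$$
By Hölder's inequality $p^3\le\rho q^2$. Hence $p\le D^{1/3}q^{1/3}$.

Now apply Hölder's inequality in $(t,x)$, together with (6) and (9):
$$\int_0^T\!\!\int_{r/2<|x|\le r}\frac p{|x|}\le\frac2r\,W^{1/3}(CrW)^{1/3}(T|B_r|)^{1/3}\le CW^{2/3}(rT)^{1/3}.$$
Sum over $r=2^{-k}L$, $k\ge0$, and use the energy bound on $\{|x|>L\}$. The left side of (10) is then at most
$$CW^{2/3}(LT)^{1/3}+WT/L.$$
The choice $L=W^{1/4}T^{1/2}$ proves (10) and fixes $C_0$.

### Step 4. Proof of (a)

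Choose a smooth convex function $A$ on $[0,\infty)$ with $A=0$ on $[0,\frac12]$, $A'=1$ on $[1,\infty)$ and $A''\le4$. Let $a_\delta(x)=\delta A(|x|/\delta)$. Then $0\le a_\delta\le|x|$, and $\nabla a_\delta\to x/|x|$ boundedly as $\delta\to0$. Moreover,
$$0\le\nabla^2a_\delta(v,v)\le\frac4\delta|v|^2\mathbf 1_{B_\delta}+\frac{|v_\perp|^2}{|x|}.$$
The left side of (8) is nonnegative. Dividing by $T$ and using (10), we get
$$0\le \frac{R_0}T-P_0+o(1)+4N_2(\delta)+C_0W^{3/4}T^{1/2}.$$
Therefore
$$\liminf_{\delta\to0}N_2(\delta)\ge\gamma/4 . \tag{11}$$
Hölder's inequality gives $N_2^3\le N_0N_3^2$. With (9), this proves the lower bound in (a).

Finally, $N_0(\delta)\le C\int_0^T\|\rho\|_{L^{3/2}(B_\delta)}\,dt$. This would tend to zero if $\rho$ belonged to $L^1(0,T;L^{3/2}(B_1))$.

### Step 5. Proof of (b)

Suppose that the integral in (b) is finite for some $\eta$. Then the gain and loss parts of $Q_e(f)$ are finite measures on $(0,T)\times B_\eta\times\mathbb R^3$. Both are absolutely continuous. For the gain part this holds because, for fixed $(v_*,n)$, the affine map $v\mapsto v'$ has determinant $(1-e)/2\neq0$.

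Fix $R>0$ and let $F=\chi(2x/\eta)\chi(v/R)f$. By (3), $(\partial_t+v\cdot\nabla_x)F=S$ for some $S\in L^1((0,T)\times\mathbb R^6)$ supported in $|v|\le2R$. Hence
$$F(t,x,v)=F(0,x-tv,v)+\int_0^tS(s,x-(t-s)v,v)\,ds .$$
The line $t\mapsto x+tv$ meets $B_\delta$ only if $(x,v)$ lies in $Z_\delta=\{|x\times v|\le\delta|v|\}$. It then spends time at most $2\delta/|v|$ there. Consequently
$$\frac1\delta\int_0^T\!\!\int_{B_\delta}\int|v|^2F\le4R\Big(\iint_{Z_\delta}F(0)+\int_0^T\!\!\iint_{Z_\delta}|S|\Big).$$
The right side tends to zero with $\delta$, because $Z_\delta$ decreases to a null set.

By (9), velocities $|v|>R$ contribute at most $CW/R$ to $N_2(\delta)$. Since $R$ is arbitrary, $N_2(\delta)\to0$. This contradicts (11). ∎

## 3. Proof of Corollary 2

We recall the classical local theory. Write $Q_e(f)=Q^+(f,f)-\nu[f]f$, where
$$Q^+(f,h)=\frac1{e^{2}}\iint|u\cdot n|\,f({}'v)\,h({}'v_*)\,dn\,dv_*,\qquad \nu[f]=2\pi\int|u|f_*\,dv_* .$$
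The pre-collisional pair $({}'v,{}'v_*)$ has the same momentum as $(v,v_*)$ and at least as much energy. So, for $0\le t\le\beta/(2K)$, the weight
$$\mathcal M=\exp\big(-\beta|x-tv|^2-(\beta-Kt)(1+|v|^2)\big)$$
satisfies $\mathcal M({}'v)\mathcal M({}'v_*)\le\mathcal M(v)\mathcal M(v_*)$. It follows that, if $|f|,|h|\le\mathcal M$,
$$|Q^+(f,h)|+|\nu[f]h|\le C_{\beta,e}(1+|v|^2)\mathcal M=\frac{C_{\beta,e}}K(\partial_t+v\cdot\nabla_x)\mathcal M .$$

Suppose $f_0\le A\mathcal M(0)$ and take $K$ large. The iteration
$$(\partial_t+v\cdot\nabla_x+\nu[f^k])f^{k+1}=Q^+(f^k,f^k),\qquad f^{k+1}(0)=f_0,$$
then preserves $0\le f^k\le2A\mathcal M$ and contracts in the norm $\sup|f|/\mathcal M$. This gives local existence. The same bilinear estimate gives uniqueness among solutions with a Gaussian bound.

By uniqueness, the solution is rotation invariant. By its decay, it is a weak solution with bounded density on every $[0,T]$ with $T<T^*$. Theorem 1(a) therefore gives $T^*\le T$ whenever (4) holds. This proves the first assertion.

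For the explicit Gaussian the mean velocity is $-x$, so $P_0=R_0=c\lambda$. With $T=2$, condition (4) reads $c\lambda/2>C(\lambda/\kappa)^{3/4}$. This holds for $\lambda\ge C'\kappa^{-3}$. ∎

## 4. Proof of Theorem 3

### 4.1 The mechanism

Consider first the model $\partial_tf+v\partial_yf=\partial_v((\rho v-j)f)$ on $\mathbb R\times\mathbb R$, which is the quadratic case of [14]. For a smooth compactly supported solution of mass $\sigma$, put
$$m=-\frac\sigma2+\int_{-\infty}^y\rho,\qquad I=\int\Big(\frac{\sigma^2}4-m^2\Big)dy\ge0,\qquad E=\iint v^2f .$$
Then $I'=2\int mj$ and
$$I''=\iiint(v-v_*)^2ff_*=-E'.$$
So $I'\le I'(0)+E(0)$, and if this number is negative the solution cannot be global. Such data exist, because $I'(0)$ is quadratic in $f_0$ while $E(0)$ is linear.

For (5), momentum is not conserved, and the circle carries no nonconstant convex function to serve as an energy. Lemma 5 replaces $I'+E$ by a functional in which the energy weight depends on the mass coordinate $m$.

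### 4.2 Local theory

**Lemma 4.** *A smooth datum $f_0\ge0$ generates a unique maximal smooth solution $f\ge0$ of (5). If $T^*<\infty$, then $\int_0^{T^*}\|\rho\|_\infty\,dt=\infty$. Two smooth solutions that agree initially for $|x-x_0|<r<\pi$ agree for $|x-x_0|<r-t$.*

*Proof.* The term $Q_M(f)$ is an integral of products of two translates of $f$, and $Q_V(f)$ is the $\varphi$-derivative of such an integral. Use Moser's product inequality in the $H^k$ energy estimate, $k\ge2$, absorbing the derivative in $Q_V$ by the diffusion. This gives local existence and uniqueness by Picard iteration, and
$$\frac d{dt}\|f\|_{H^k}^2\le C_{k,\mu}(1+\|f\|_\infty^2)\|f\|_{H^k}^2 .$$
So the solution stays smooth as long as it is bounded.

At a negative global minimum of $f(t)$ we have $Q(f)\ge-C\|f\|_\infty\|f_-\|_\infty$. Gronwall's lemma then gives $f\ge0$. At a global maximum we have $Q(f)\le3\rho\|f\|_\infty$, which gives the continuation criterion.

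For $w=f-\tilde f$ we have, at each $(t,x)$,
$$\int w\,(Q(f)-Q(\tilde f))\,d\varphi\le C\int w^2\,d\varphi,$$
where $C$ depends on the $C^1$ norms of the two solutions. (For $Q_V$, integrate by parts the term containing $\partial_\varphi w$.) Since $|\omega|=1$, Gronwall's lemma applies to $\int_{|x-x_0|<r-t}\int w^2$. ∎

### 4.3 A monotone functional

From now on write $v=\cos\varphi$ and $v_*=\cos\varphi_*$, and let $d=d(\varphi,\varphi_*)$ be the distance on $\mathbb T$. Angles are represented in $(-\pi,\pi]$. Both operators have the weak form
$$\int\chi\,Q(f)\,d\varphi=\frac12\iint[\chi]\,ff_*\,d\varphi\,d\varphi_* .$$
For $Q_M$, with $\theta$ the midpoint of the short arc from $\varphi$ to $\varphi_*$,
$$[\chi]=\begin{cases}2\chi(\theta)-\chi(\varphi)-\chi(\varphi_*),&d<\pi/2,\\ \chi(\varphi+\pi)+\chi(\varphi_*+\pi)-\chi(\varphi)-\chi(\varphi_*),&d\ge\pi/2.\end{cases}$$
For $Q_V$,
$$[\chi]=(\chi'(\varphi)-\chi'(\varphi_*))\sin(\varphi_*-\varphi).$$
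For a function $\Phi(m,\varphi)$, define
$$\mathcal L\Phi=(v-v_*)\big(\partial_m\Phi(m,\varphi)-\partial_m\Phi(m,\varphi_*)\big)+[\Phi(m,\cdot)] .$$
Fix $\varphi_0=\pi/30$ and $v_0=\cos\varphi_0$.

**Lemma 5.** *For each of the two operators there are $m_0\in(0,\frac1{16}]$, $C>0$ and a smooth function $\Theta(m,\varphi)$ such that, for $|m|\le m_0$ and all $\varphi,\varphi_*$,*
$$\mathcal L\Theta\le0,\qquad 0\le\Theta-2m(v-v_0)\le C\,d(\varphi,\varphi_0)^2 . \tag{12}$$

*Proof.* Choose a smooth $\psi(\varphi)$ supported in $|\varphi|<\pi/6$ and equal to $v-v_0$ near $\varphi_0$. It suffices to find a smooth $\Phi$ such that, for small $|m|$,
$$C^{-1}d(\varphi,\varphi_0)^2\le\Phi\le C\,d(\varphi,\varphi_0)^2,\qquad|\mathcal L(m\psi)|\le-C\mathcal L\Phi . \tag{13}$$
Indeed, $\Theta=2m\psi+C_1\Phi$ then satisfies (12) for large $C_1$. Note that
$$\mathcal L(m\psi)=(v-v_*)(\psi-\psi_*)+m[\psi].$$

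**The operator $Q_M$.** Let
$$\Lambda=\{\tfrac\pi5\le|\varphi|\le\tfrac{4\pi}5\}\subset\Lambda'=\{\tfrac\pi6\le|\varphi|\le\tfrac{5\pi}6\}.$$
Choose $U\in C^\infty(\mathbb T)$ with
$$U=\begin{cases}(\varphi-\varphi_0)^2,&|\varphi|\le\pi/10,\\ 2+(|\varphi|-\pi/2)^2,&\varphi\in\Lambda',\\ 1+(\pi-|\varphi|)^2,&|\varphi|\ge9\pi/10.\end{cases}$$
Interpolate so that $U>U(0)$ on the two gaps near $0$, and $U>1$ on the two gaps near $\pi$.

Choose a smooth, odd, nondecreasing function $H$ whose derivative vanishes exactly on $[-\cos\frac\pi5,\cos\frac\pi5]\cup\{\pm v_0\}$. Put
$$h(\varphi)=H(v)-H(v_0),\qquad \mathcal B=(v-v_*)(h-h_*)\ge0,\qquad \Phi=U-Kmh .$$
Since $h(\varphi_0)=h'(\varphi_0)=0$, we have $|h|\le CU$. Also
$$-\mathcal L\Phi=K\mathcal B-[U]+Km[h].$$

Let $w=d^2$ if $d<\pi/2$, and $w=\mathcal B$ if $d\ge\pi/2$. We show that, for a fixed large $K$ and $|m|\le1$,
$$K\mathcal B-[U]\ge cw,\qquad|[h]|+|\mathcal L(m\psi)|\le Cw, \tag{14}$$
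with $c>0$. This implies (13) for small $|m|$.

*Alignment, $d<\pi/2$.* The second inequality in (14) follows from Taylor's formula. For the first, write the two angles as $\theta\pm a$. The functions
$$X=\frac{\mathcal B}{a^2},\qquad Y=\frac{U(\theta+a)+U(\theta-a)-2U(\theta)}{a^2}$$
extend continuously to $\mathbb T\times[0,\pi/4]$, with $X(\theta,0)=4H'(\cos\theta)\sin^2\theta$ and $Y(\theta,0)=U''(\theta)$. We check that $Y>0$ wherever $X=0$. There are four cases.

1. $a=0$. Then $\theta\in\Lambda\cup\{0,\pi,\pm\varphi_0,\pm(\pi-\varphi_0)\}$, so $Y=2$.
2. $a>0$ and $v=v_*$. Then $\theta\in\{0,\pi\}$. If $a\le\pi/10$, then $Y=2$. Otherwise $U(\theta\pm a)>U(\theta)$.
3. $a>0$ and both angles lie in the same arc of $\Lambda$. Then $Y=2$.
4. The angles lie in different arcs of $\Lambda$. Then $\theta$ is within $\frac\pi4-\frac\pi5=\frac\pi{20}$ of $0$ or $\pi$, so $U(\theta)<2\le U(\theta\pm a)$.

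Thus $X>0$ on the compact set $\{Y\le0\}$. Hence $KX+Y$ has a positive minimum for large $K$, which is the first inequality in (14).

*Reversal, $d\ge\pi/2$.* It suffices to show that $[U]$, $\mathcal L(m\psi)$ and $[h]$ are $O(\mathcal B)$.

The set $\Lambda'$ is invariant under $\varphi\mapsto\varphi+\pi$. On it, $U$ is $\pi$-periodic and $\psi=0$. So $[U]=\mathcal L(m\psi)=0$ if both angles lie in $\Lambda'$. Otherwise, by the symmetries of $\mathcal B$, we may assume $|\varphi|<\pi/6$. Then $|\varphi_*|>\pi/3$, so
$$\mathcal B\ge(\cos\tfrac\pi6-\tfrac12)H(\cos\tfrac\pi6)>0.$$
Since $[U]$ and $\mathcal L(m\psi)$ are bounded, both are $O(\mathcal B)$.

Finally, $[h]=-2(H(v)+H(v_*))$, which vanishes if both angles lie in $\Lambda$. Otherwise we may assume $|\varphi|<\pi/5$, so that $|\varphi_*|>3\pi/10$. Then $H(v_*)\le0\le H(v)$ and $v-v_*\ge\cos\frac\pi5-\cos\frac{3\pi}{10}$. Hence
$$|[h]|\le2(H(v)-H(v_*))\le C\mathcal B .$$
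This proves (14).

**The operator $Q_V$.** Now let $\mathcal C=\{v\ge\frac34\}$ and $\Lambda=\{|v|\le\frac14\}$, and assume $|m|\le\frac1{16}$. Choose a smooth $U$, positive away from $\varphi_0$, with $U=(\varphi-\varphi_0)^2$ on $\mathcal C$ and $U=1$ on $\Lambda$. Choose a smooth $h$ with $h=0$ on $\mathcal C$ and $h=-1$ on $\Lambda$. For $\Phi_1=U-Kmh$ with $K$ large:

- on $\mathcal C\times\mathcal C$, we have $d<\pi/2$ and $\mathcal L\Phi_1=-2d\sin d\le-d^2$;
- on $\mathcal C\times\Lambda$ and $\Lambda\times\mathcal C$, we have $\mathcal L\Phi_1\le C-K/2\le-d^2$;
- on $\Lambda\times\Lambda$, we have $\mathcal L\Phi_1=\mathcal L(m\psi)=0$.

For all pairs, $|\mathcal L\Phi_1|+|\mathcal L(m\psi)|\le C_Kd^2$.

For the remaining pairs we use the quantity $v+m$, which is a known first integral of the model in §4.1 (see [20]). For smooth $\Gamma$, the identity
$$\cos\varphi-\cos\varphi_*-\sin\varphi\,\sin(\varphi_*-\varphi)=(1-\cos d)\cos\varphi$$
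gives
$$\mathcal L\big(\Gamma(v+m)\big)=(1-\cos d)\big(v\,\Gamma'(v+m)+v_*\Gamma'(v_*+m)\big).$$
Choose a smooth $\Gamma\ge0$ on $[-2,2]$ with
$$\Gamma'>0\text{ on }[-2,-\tfrac18),\quad \Gamma'=0\text{ on }[-\tfrac18,\tfrac18],\quad \Gamma'<0\text{ on }(\tfrac18,\tfrac78),\quad \Gamma=0\text{ on }[\tfrac78,2].$$
Then $v\,\Gamma'(v+m)\le0$ always, and $v\,\Gamma'(v+m)\le-c<0$ for $\varphi\notin\mathcal C\cup\Lambda$.

For large $K'$, the function $\Phi=\Phi_1+K'\Gamma(v+m)$ therefore satisfies $\mathcal L\Phi\le0$ everywhere and $\mathcal L\Phi\le-d^2$ outside $\Lambda\times\Lambda$. Both $h$ and $\Gamma(v+m)$ vanish for $v\ge\frac{15}{16}$, which is a neighbourhood of $\varphi_0$. So (13) holds for small $|m|$. ∎

### 4.4 The initial data

For a smooth $g(z,\varphi)\ge0$ of mass $m_0$, supported in $|z|<1$, put
$$m_g(z)=-\frac{m_0}2+\int_{-1}^z\!\int g,\qquad G_0=\iint\Theta(m_g(z),\varphi)\,g\,dz\,d\varphi .$$
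We can arrange $G_0<0$. Place half of the mass in $z<0$ at the angle $\varphi_0-\eta$, and half in $z>0$ at the angle $\varphi_0+\eta$. By (12),
$$G_0\le-\tfrac12m_0^2\sin\varphi_0\sin\eta+Cm_0\eta^2,$$
which is negative for small $\eta>0$. It stays negative after a slight smoothing in $\varphi$. Fix such a smooth $g$.

For small $\ell>0$, set
$$\tau=4/|G_0|,\qquad T=\tau\ell,\qquad L=(\tau+2)\ell .$$
By approximation in $L^p$ at fixed mass, we may assume that $\bar f$ is smooth, strictly positive, and equal to a constant $\bar c$ for $x$ near $0$. Let $\zeta\in C_c^\infty(\mathbb R^2;[0,1])$ equal $1$ for $|x|\le3$. Let $\xi(x,\varphi)\ge0$ be a fixed smooth function of mass one, supported away from $x=0$. Define
$$f_0=\bar f+\zeta(x/L)\,\ell^{-1}g(x_1/\ell,\varphi)-\alpha_\ell\,\xi,$$
where $\alpha_\ell=O(\ell)$ is the mass of the middle term.

For small $\ell$, the datum $f_0$ is smooth and positive and has the mass of $\bar f$. Also $\|f_0-\bar f\|_{L^p}=O(\ell^{2/p-1})$, which tends to zero. By Lemma 4, it remains to show that $T^*\le T$ for small $\ell$.

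### 4.5 The contradiction

Suppose that $T^*>T$. On $|x|<3L$ the datum is independent of $x_2$, and it equals $\bar c$ where $|x_1|\ge\ell$. Constants solve (5). Using Lemma 4, compare $f$ with its translates in $x_2$ and with the constant $\bar c$. This shows that $F(t,y,\varphi)=f(t,(y,0),\varphi)$ satisfies, for $t\le T$,
$$\partial_tF+v\partial_yF=\mu\partial_\varphi^2F+Q(F)\quad\text{for }|y|\le L,\qquad F|_{y=\pm L}=\bar c .$$

Let $\rho=\int F\,d\varphi$ and $j=\int vF\,d\varphi$. Since $j=0$ at $y=\pm L$, the mass
$$\sigma=\int_{-L}^L\rho\,dy=m_0+4\pi\bar cL$$
is constant in time. For small $\ell$ it is at most $2m_0$. Put $m=-\sigma/2+\int_{-L}^y\rho$. Then $|m|\le\sigma/2\le m_0$, $\partial_ym=\rho$ and $\partial_tm=-j$. Define
$$I(t)=\int_{-L}^L\Big(\frac{\sigma^2}4-m^2\Big)dy\ge0,\qquad G(t)=\int_{-L}^L\!\int\Theta(m,\varphi)F\,d\varphi\,dy .$$

Since $\int m\rho\,dy=0$, the lower bound in (12) gives
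$$I'=2\int mj\,dy=\iint2m(v-v_0)F\le G .$$

Next, $(\partial_t+v\partial_y)m=\int(v-v_*)F_*\,d\varphi_*$. Differentiating $G$ and symmetrizing in $(\varphi,\varphi_*)$, we obtain
$$G'=\frac12\iiint\mathcal L\Theta\,FF_*+\mu\iint\partial_\varphi^2\Theta\,F-\bar c\int v\big(\Theta(\tfrac\sigma2,\varphi)-\Theta(-\tfrac\sigma2,\varphi)\big)\,d\varphi .$$
The first term is nonpositive by (12). Hence $G'\le C(\mu+\bar c)$, with $C$ independent of $\ell$.

As $\ell\to0$ we have $G(0)\to G_0$, so $G(0)\le G_0/2$ for small $\ell$. Treating $|y|\le\ell$ and $|y|>\ell$ separately gives
$$I(0)\le\tfrac12\sigma^2\ell+4\pi\bar c\,\sigma L^2\le\ell$$
for small $\ell$. Therefore
$$0\le I(T)\le\ell+\tfrac12G_0T+C(\mu+\bar c)T^2=-\ell+O(\ell^2).$$
This is impossible for small $\ell$. Hence $T^*\le\tau\ell<\varepsilon$, and Lemma 4 gives $\int_0^{T^*}\|\rho\|_\infty\,dt=\infty$. ∎
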